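\documentclass{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\pD}{{}^{\mathfrak p}\mathrm{D}}

\begin{document}

\title{Reducible complete intersections and the integral Nori conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cohomological form of the integral Nori conjecture. Let $X$ be a very general complete intersection of dimension $n$ in an arbitrary smooth projective variety $Y$, with all degrees at least $2n$. We show that the classes of positive-dimensional cycles on $X$ lift additively to the integral cohomology of $Y$, compatibly with the restriction of cycles from $Y$. The bound $2n$ is optimal. For cellular $Y$, this shows that the restriction of Chow groups is split injective in codimension less than $n$, and it gives the Chow groups of hypersurface complements predicted by Asok--Fasel--Hopkins \cite{afh}.
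\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. Let $Y$ be a smooth connected projective variety and let $i:X\hookrightarrow Y$ be a smooth complete intersection of ample divisors, with $\dim X=n$. By the Lefschetz hyperplane theorem, the map
\[
i^*:\HH^a(Y,\Z)\longrightarrow \HH^a(X,\Z)
\]
is bijective for $a<n$ and injective for $a=n$. For $a>n$ it can have both a kernel and a cokernel. Algebraic cycles are expected to satisfy a Lefschetz theorem in a range twice as large.

\begin{conj}[Integral Nori Conjecture]\label{conj}
If $X$ is very general of sufficiently high multidegree, then the restriction $\CH^p(Y)\to\CH^p(X)$ is an isomorphism for $p<n$.
\end{conj}

With rational coefficients, this was conjectured by Nori \cite{nori}. The integral form is due to Totaro; it is recorded for hypersurfaces in \cite[Conjecture 3.2.3]{afh}. The main evidence for the rational form is Nori's connectivity theorem, for which explicit degree bounds were given by Paranjape \cite{par}. It implies that, for $p<n$, the rational class of a cycle on $X$ comes from $Y$, and that a cycle on $Y$ with nonzero rational class has nonzero restriction to $X$. The proof uses Hodge theory and gives no information on torsion or divisibility.

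The integral versions of these two statements have remained open. For $Y=\PP^N$, the first one says that $\deg X$ divides the degree of every curve on $X$, which is a question of Griffiths--Harris \cite{gh} when $X$ is a threefold in $\PP^4$. Building on a construction of Koll\'ar \cite{kollar}, Paulsen \cite{paulsen} proved this for hypersurfaces whose degree lies in a set of positive density. For complete intersections of large multidegree, Chen--Church--Zhao \cite{ccz} proved that every curve has degree at least $\deg X$. In this paper we prove both integral statements, for every $Y$ and in every codimension.

The difficulty is that a cycle on $X$ is only defined over an unknown finite cover of the parameter space, and taking a trace destroys the integral information. We restrict the cycle to the whole family of complete intersections whose equations are products of $m$ factors. There its class can be analyzed, by Mayer--Vietoris, on the intersections of the factors. If an intersection involves few factors, then each equation has a factor which is still free, and a Lefschetz theorem in these free variables removes the cover. If it involves many factors, then it so rarely contains a subvariety of the relevant dimension that it contributes nothing. The argument needs the following kind of positivity.

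\begin{defn}
A line bundle has \textit{length at least $m$} if it is a tensor product of $m$ very ample line bundles. For example, $\mathcal O_Y(d)$ has length at least $m$ if $\mathcal O_Y(1)$ is very ample and $d\geq m$.
\end{defn}

\begin{thm}[Theorem \ref{thm general}]\label{thm intro}
Let $Y$ be a smooth connected projective variety of dimension $n+r$. Let $0\leq p<n$ and put $k=n-p$. Let $L_1,\ldots,L_r$ be line bundles of length at least $m$, where
\begin{equation}\label{eq bound}
mk\geq (p+1)(k+1).
\end{equation}
Let $X$ be the intersection of very general members of $|L_1|,\ldots,|L_r|$. Then there is a homomorphism
\[
\lambda:\CH^p(X)\longrightarrow \HH^{2p}(Y,\Z)
\]
which vanishes on algebraically trivial cycles and has the following properties.

(1) $\lambda(y|_X)=[y]$ for all $y\in \CH^p(Y)$.

(2) $\lambda(z)|_X=[z]$ for all $z\in\CH^p(X)$.

(3) For every $z$, some positive multiple of $\lambda(z)$ is an algebraic class on $Y$.
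\end{thm}

The value $m=2n$ satisfies \eqref{eq bound} for all $p<n$, whatever $Y$ and $r$ are. For $n\geq2$ it cannot be lowered, because a hypersurface of degree $2n-1$ in $\PP^{n+1}$ contains a line.

\begin{cor}[Corollary \ref{cor chow}]
Assume that the $L_i$ have length at least $2n$, and let $p<n$.

(1) If $Y$ satisfies the integral Hodge conjecture in degree $2p$, then every cycle of codimension $p$ on $X$ has the same integral class as the restriction of a cycle on $Y$.

(2) If the cycle class maps of $Y$ are bijective, for example if $Y$ is a toric variety or a flag variety, then $\CH^p(Y)\to\CH^p(X)$ is split injective. If moreover $r=1$, then
\[
\CH^{p+1}(Y\backslash X)=\CH^{p+1}(Y)\,/\,c_1(L_1)\cdot\CH^{p}(Y).
\]
\end{cor}

The last formula was derived from Conjecture \ref{conj} in \cite[\S 3.2]{afh}, in the study of non-algebraizable vector bundles. In projective space our result takes the following form.

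\begin{thm}[Theorem \ref{thm projective}]
Let $X\subset\PP^{n+r}$ be a very general complete intersection of multidegree $(d_1,\ldots,d_r)$ and let $1\leq k\leq n$. If $d_i\geq (n-k+1)(k+1)/k$ for all $i$, then the degree of every $k$-dimensional subvariety of $X$ is divisible by $d_1\cdots d_r$.
\end{thm}

\begin{rmk}
We do not prove the part of Conjecture \ref{conj} which concerns homologically trivial cycles. Surjectivity on such cycles is open even with rational coefficients.

Degenerations to reducible complete intersections are used in \cite{gh} and \cite{ccz}. Degenerations with many parameters were used by Engel--de Gaay Fortman--Schreieder \cite{egs} to obstruct integral classes on abelian varieties. Lefschetz theorems which hold on an arbitrary cover of projective space go back to Deligne, Fulton--Lazarsfeld \cite{fl} and Goresky--MacPherson \cite{gm}; we use them in the language of \cite{bbd}. The method of the dimension count in Lemma \ref{lem count} is standard; compare \cite{tseng}.
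\end{rmk}

\section{Cycle classes on reducible complete intersections}

We keep the notation of Theorem \ref{thm intro} and assume \eqref{eq bound}. Put
\[
N=n+r,\qquad c=p+r=N-k,\qquad e=c_1(L_1)\cdots c_1(L_r)\in\HH^{2r}(Y,\Z).
\]
Varieties are allowed to be reducible. A complex of sheaves and its pullbacks are denoted by the same symbol.

\subsection{A Mayer--Vietoris process}

Write $L_i=A_{i1}\otimes\cdots\otimes A_{im}$ with each $A_{ij}$ very ample. We enlarge the spaces of sections by adding redundant coordinates. Set $M=2N+m$ and
\[
W_{ij}=\HH^0(Y,A_{ij})\oplus\C^M,\qquad W_i=\HH^0(Y,L_i)\oplus (W_{i1}\otimes\cdots\otimes W_{im}).
\]
For a vector $w$ in one of these spaces, $\bar w$ denotes its first component, which is a section on $Y$. Consider the products of spaces of lines
\[
S=\prod_{i,j}\PP(W_{ij}),\qquad B=\prod_i\PP(W_i).
\]
The multilinear maps
\[
(w_{i1},\ldots,w_{im})\longmapsto(\bar w_{i1}\cdots \bar w_{im},\; w_{i1}\otimes\cdots\otimes w_{im})
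\]
define a closed embedding $S\hookrightarrow B$, since their second components give Segre embeddings.

Let $\cX\subset Y\times B$ be the universal complete intersection, defined by $\bar w_1(y)=\cdots=\bar w_r(y)=0$. It is a fiber product of projective bundles over $Y$. Let $G_{ij}\subset Y\times S$ be the divisor $\bar w_{ij}(y)=0$. As a set, the restriction of $\cX$ to $S$ is
\[
\cX_S=\bigcap_{i=1}^r\bigcup_{j=1}^m G_{ij}.
\]
An \textit{index} is a tuple $J=(J_1,\ldots,J_r)$ of nonempty subsets of $\{1,\ldots,m\}$. We put
\[
t(J)=\sum_i(|J_i|-1),\qquad G_J=\bigcap_i\bigcap_{j\in J_i}G_{ij},\qquad \Sigma_{J,u}=\{s\in S:\dim G_{J,s}\geq u\}.
\]

\begin{lem}\label{lem count}
If $t(J)\geq m-1$ and $k\leq u\leq N$, then
\[
\codim_S\Sigma_{J,u}+2(N-u)>2c+t(J).
\]
\end{lem}
\begin{proof}
Write $t=t(J)$. The fiber $G_{J,s}$ is obtained from $Y$ by imposing $t+r$ equations one after another. If it has dimension at least $u$, then at most $N-u$ of the equations lower the dimension. Each of the others vanishes on a component, of dimension at least $u$, of the zero set of the preceding equations. A very ample line bundle embeds such a component with a linear span of dimension at least $u$. Hence, once the preceding equations are fixed, this equation lies in a finite union of linear subspaces of codimension at least $u+1$. This happens at least $t+r-N+u$ times, and so
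\[
\codim_S\Sigma_{J,u}\geq (u+1)(t-n+u).
\]
By \eqref{eq bound} we have $tk\geq p(k+1)+1$, that is, $(k+1)(t-p)\geq t+1$. With $u=k+v$, we obtain
\[
\codim_S\Sigma_{J,u}\geq (k+1)(t-p+v)\geq t+1+2v.
\]
The lemma follows because $2(N-u)=2c-2v$.
\end{proof}

A \textit{system} $F=(F_J)$ is a collection of closed subvarieties of $Y\times S$ such that $F_{J'}\subseteq F_J$ whenever $J_i\subseteq J'_i$ for all $i$. It defines a bounded complex of sheaves $K(F)$ with
\[
K(F)^t=\bigoplus_{t(J)=t}\Z_{F_J}.
\]
The differential consists of the restriction maps, with the signs of a tensor product of $r$ \v Cech complexes. For a complex of sheaves $\mathcal E$ we define, in the derived category,
\[
\HH^a(F,\mathcal E)=\Hom(K(F),\mathcal E[a]).
\]
These groups are covariant for inclusions of systems, and there is a natural spectral sequence
\begin{equation}\label{eq ss}
\mathrm E_1^{-t,a}=\bigoplus_{t(J)=t}\HH^a_{F_J}(Y\times S,\mathcal E)\Longrightarrow\HH^{a-t}(F,\mathcal E).
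\end{equation}
The construction works in the Zariski topology and in the classical topology. It also works after any base change $R\to S$, and we write $F_R$ for the system of preimages.

We will use three systems $E\subseteq D\subseteq G$. The system $G$ was defined above. If $t(J)\leq m-2$, we set $E_J=D_J=G_J$. If $t(J)\geq m-1$, we set
\[
E_J=\emptyset,\qquad D_J=\{(y,s)\in G_J:\dim_y G_{J,s}\geq k\}.
\]
The last set is closed by the semicontinuity of fiber dimension. The complex $K(G)$ is the tensor product of the Mayer--Vietoris resolutions of the sheaves $\Z_{G_{i1}\cup\cdots\cup G_{im}}$. All stalks are free, so $K(G)$ is a resolution of $\Z_{\cX_S}$. Thus
\[
\HH^a(G,\mathcal E)=\HH^a_{\cX_S}(Y\times S,\mathcal E),
\]
and the same holds after base change.

\subsection{Local situation}

We first pass from $G$ to $D$. This is the step which uses the algebraicity of a class.

For a variety $V$, let $\Z(c)$ be the complex of Zariski sheaves on $V$ obtained as the derived direct image of the motivic complex of weight $c$ from the cdh site. We use the following standard properties.
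\begin{itemize}
\item[(M1)] The groups $\HH^a_F(V,\Z(c))$, for $F\subseteq V$ closed, are contravariant and have long exact sequences for abstract blow-ups \cite{sv}.
\item[(M2)] If $V$ is smooth of pure dimension $\nu$, then $\HH^a_F(V,\Z(c))$ is the higher Chow group $\CH_{\nu-c}(F,2c-a)$; see \cite[Theorems 14.20 and 19.1]{mvw} and \cite{bloch}. In particular it equals $\CH_{\nu-c}(F)$ for $a=2c$, and it vanishes for all $a$ if $\codim F>c$.
\item[(M3)] The cycle class map is induced by a morphism $\Z(c)\to R\epsilon_*\Z$ compatible with pullbacks, where $\epsilon$ maps the classical topology to the Zariski topology. On smooth varieties this is the Betti realization \cite{lec}. It extends to all varieties because singular cohomology satisfies cdh descent.
\end{itemize}

\begin{lem}\label{lem motivic}
For every variety $R$ over $S$, the map $\HH^{2c}(D_R,\Z(c))\to\HH^{2c}(G_R,\Z(c))$ is an isomorphism.
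\end{lem}
\begin{proof}
Let $V\subseteq Y\times R$ be open and let $F\subseteq V$ be closed, with all fibers over $R$ of dimension less than $k$. We claim that $\HH^*_F(V,\Z(c))=0$. If $R$ is smooth, then $\codim F>N-k=c$ and (M2) applies. In general, take a resolution $R'\to R$. It is an isomorphism outside a closed subset $R_1\subset R$ such that both $R_1$ and its preimage have dimension less than $\dim R$. The claim follows from (M1) by induction on $\dim R$.

Apply the claim to $V=(Y\times R)\backslash (D_J)_R$ and $F=(G_J)_R\backslash (D_J)_R$. It shows that the cohomology with supports in $(D_J)_R$ equals the cohomology with supports in $(G_J)_R$. We conclude by \eqref{eq ss}.
\end{proof}

The next two steps are topological. Let $\pi:T\to B$ be an \'etale morphism from a connected variety, and put $\cP=R\pi_*\Z$ in the classical topology. We recall some facts on the middle perverse $t$-structure for bounded constructible complexes with coefficients in a finite field.
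\begin{itemize}
\item[(P1)] If $f$ has fibers of dimension at most $\nu$, then $Rf_*$ sends $\pD^{\geq a}$ to $\pD^{\geq a-\nu}$. If $\iota$ is a locally closed immersion, then $\iota^!$ preserves $\pD^{\geq a}$ \cite[4.2.4]{bbd}.
\item[(P2)] Restriction to a subvariety locally defined by $\nu$ equations sends $\pD^{\geq a}$ to $\pD^{\geq a-\nu}$ \cite[4.1.10]{bbd}.
\item[(P3)] On an affine variety, an object of $\pD^{\geq a}$ has no compactly supported cohomology in degrees less than $a$ \cite[4.1.2]{bbd}.
\item[(P4)] On a variety of dimension $\nu$, an object of $\pD^{\geq a}$ has its cohomology sheaves in degrees at least $a-\nu$.
\end{itemize}
By (P1) and (P2), for every smooth connected closed subvariety $V\subseteq B$ and every prime $\ell$, we have
\begin{equation}\label{eq depth}
\cP|_V\otimes^L\Z/\ell\Z\;\in\;\pD^{\geq\dim V}(V).
\end{equation}
A complex with finitely generated cohomology lies in degrees at least $a$ if all its reductions modulo primes do. Hence the lower bounds on degrees which we deduce from \eqref{eq depth} hold with integral coefficients.

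\begin{lem}\label{lem depth}
The map $\HH^{2c}(E,\cP)\to\HH^{2c}(D,\cP)$ is an isomorphism.
\end{lem}
\begin{proof}
The kernel of the surjection $K(D)\to K(E)$ consists of the terms with $t(J)\geq m-1$. It therefore suffices to show, for such $J$, that
\[
\HH^a_{D_J}(Y\times S,\cP)=0\quad\text{for } a\leq 2c+t(J).
\]
For $k\leq u\leq N$, let $\Sigma^u=\Sigma_{J,u}\backslash\Sigma_{J,u+1}$ and let $D^u$ be the part of $D_J$ over $\Sigma^u$. We have the inclusions $\iota:\Sigma^u\to S$ and $\eta:D^u\to Y\times S$, and the projection $q:D^u\to\Sigma^u$. The complex $R\Gamma_{D_J}(Y\times S,\cP)$ is a successive extension of the complexes $R\Gamma(D^u,\eta^!\cP)$. As $Y$ is a complex manifold of dimension $N$, we have $\pr_S^*=\pr_S^![-2N]$, and hence
\[
\eta^!\cP=q^!\iota^!(\cP|_S)[-2N].
\]
By \eqref{eq depth}, (P1) and (P4), the complex $\iota^!(\cP|_S)$ lies in degrees at least $\codim_S\Sigma^u$. The fibers of $q$ have dimension at most $u$, so $Rq_!$ has cohomological dimension at most $2u$ and $q^!$ lowers degrees by at most $2u$. Thus $\eta^!\cP$ lies in degrees at least $\codim_S\Sigma^u+2(N-u)$. This number exceeds $2c+t(J)$ by Lemma \ref{lem count}.
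\end{proof}

Choose Hermitian norms on the $W_i$ and let $\hat B$ be the product of their unit spheres. This is a principal $(S^1)^r$-bundle over $B$. A hat will indicate base change along $\hat B\to B$. Consider the complex of abelian groups
\[
C=R\Gamma(\hat B,\cP)=R\Gamma(\hat T,\Z).
\]
We regard $C$ as a complex of constant sheaves. Adjunction gives a morphism $C\to\cP$ on $\hat B$.

\begin{lem}\label{lem lefschetz}
The morphism $C\to\cP$ induces isomorphisms
\[
\HH^{2c}(\hat E,C)\cong\HH^{2c}(\hat E,\cP),\qquad \HH^{2c}(Y\times\hat S,C)\cong\HH^{2c}(Y\times\hat S,\cP).
\]
\end{lem}
\begin{proof}
Call a morphism an \textit{$M$-equivalence} if its cone lies in degrees at least $M$. Let $\Lambda=\prod_i\Lambda_i\subseteq B$ be a product of linear subspaces with $\dim\Lambda_i\geq M$. We claim that $R\Gamma(B,\cP)\to R\Gamma(\Lambda,\cP)$ is an $M$-equivalence. It is enough to treat a single step $\PP^{\nu-1}\times P\subset\PP^\nu\times P$, where $\nu>M$ and $P$ is the product of the other factors. By \eqref{eq depth} and (P1), the direct image $\cP'$ of $\cP|_{\PP^\nu\times P}$ on $\PP^\nu$ lies in $\pD^{\geq\nu}$ modulo every prime. By proper base change, the cone for this step is $R\Gamma_c(\mathbb A^\nu,\cP')[1]$. It lies in degrees at least $\nu-1$ by (P3), which proves the claim. The Gysin sequences of the $r$ circle bundles now show that
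\begin{equation}\label{eq lefschetz}
C=R\Gamma(\hat B,\cP)\longrightarrow R\Gamma(\hat\Lambda,\cP)
\end{equation}
is an $M$-equivalence.

Let $t(J)\leq m-2$. For every $i$ we can choose $j_i\notin J_i$. Write $S=S'\times\prod_i\PP(W_{ij_i})$ and let $q:\hat S\to S'$ be the projection. The embedding $S\subset B$ is linear in each variable, so every fiber of $q$ has the form $\hat\Lambda$ with $\Lambda$ as above. Consider the morphisms
\[
C\longrightarrow Rq_*C\longrightarrow Rq_*\cP
\]
on $S'$. The composite is an $M$-equivalence, by proper base change and \eqref{eq lefschetz}. The cone of the first morphism lies in degrees greater than $2M$, since $\hat\Lambda$ is a product of spheres of dimension greater than $2M$. Hence the second morphism is an $M$-equivalence.

The set $\hat E_J=\hat G_J$ is the preimage of a closed subset of $Y\times S'$. It follows that
\[
R\Gamma_{\hat E_J}(Y\times\hat S,C)\longrightarrow R\Gamma_{\hat E_J}(Y\times\hat S,\cP)
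\]
is an $M$-equivalence, and so is the corresponding map without supports. Since $2c+m-2<M$, the lemma follows from \eqref{eq ss}.
\end{proof}

Finally, we need a way to return to $Y$. Let $O\subset Y\times\hat S$ be the complement of all the $\hat G_{ij}$ with $j\geq2$, and let $Q=O\cap\hat{\cX}_S$.

\begin{lem}\label{lem open}
The set $Q$ is the transversal zero locus in $O$ of the tautological section $(\bar w_1(y),\ldots,\bar w_r(y))$ of $\pr_Y^*(\bigoplus_i L_i)$. The projections $O\to Y$ and $Q\to Y$ induce isomorphisms on integral cohomology in degrees at most $2N$.
\end{lem}
\begin{proof}
Locally on $O$, the section $\bar w_i(y)$ is a nowhere vanishing multiple of $\bar w_{i1}(y)$. This gives the first statement. Both projections factor through
\[
O'=\Big\{(y,([w_{ij}]))\in Y\times\prod_{i,\;j\geq2}\PP(W_{ij}):\ \bar w_{ij}(y)\neq0\text{ for all } i \text{ and } j\geq 2\Big\},
\]
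which is a bundle of affine spaces over $Y$. The map $O\to O'$ is a fiber bundle whose fiber is a product of spheres in the spaces $W_{i1}$. The same is true for $Q\to O'$, with $W_{i1}$ replaced by the hyperplane $\bar w_{i1}(y)=0$. All these spheres have dimension at least $2M-1>2N+1$.
\end{proof}

\subsection{Global situation}

By an \textit{alteration} we mean a smooth connected projective variety $\bar T$ with a surjective generically finite morphism $\rho:\bar T\to B$. We put
\[
Z(\bar T)=\CH_{k+\dim B}(\cX_{\bar T})=\HH^{2c}_{\cX_{\bar T}}(Y\times\bar T,\Z(c)).
\]
This group is contravariant for morphisms of alterations over $B$. If the fiber $\cX_x$ over a point $x\in\bar T$ is smooth of dimension $n$, then a class $z\in Z(\bar T)$ restricts to a class $z_x\in\CH^p(\cX_x)$.

\begin{prop}\label{prop global}
For every alteration $\bar T$ there is a homomorphism $\lambda_{\bar T}:Z(\bar T)\to\HH^{2p}(Y,\Z)$, such that the following hold.

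(1) If $g:\bar T'\to\bar T$ is a morphism of alterations, then $\lambda_{\bar T'}(g^*z)=\lambda_{\bar T}(z)$.

(2) If $i:\cX_x\hookrightarrow Y$ is a smooth fiber of dimension $n$, then $e\cup\lambda_{\bar T}(z)=i_*[z_x]$.

(3) If $y\in\CH^p(Y)$, then $\lambda_B(\pr_Y^*y)=[y]$.

(4) If $z$ is supported over a proper closed subset of $\bar T$, then $\lambda_{\bar T}(z)=0$.
\end{prop}

\begin{proof}
Choose a dense open subset $T\subseteq\bar T$ which is \'etale over $B$, and let $\cP$ and $C$ be as above. Evaluation at a point of $\hat T$ is a morphism $C\to\Z$ in the derived category. It does not depend on the point, since $\hat T$ is connected. Put $R=(\bar T\times_BS)_{\mathrm{red}}$. Proper base change and the morphism $R\rho_*\Z\to\cP$ give a map $\HH^{2c}(D_R,\Z)\to\HH^{2c}(D,\cP)$. Using (M3) and Lemmas \ref{lem motivic}, \ref{lem depth} and \ref{lem lefschetz}, we form the composite
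\begin{equation}\label{eq chain}
\begin{split}
Z(\bar T)&\longrightarrow\HH^{2c}(G_R,\Z(c))\xleftarrow{\ \sim\ }\HH^{2c}(D_R,\Z(c))\longrightarrow\HH^{2c}(D_R,\Z)\\
&\longrightarrow\HH^{2c}(D,\cP)\xleftarrow{\ \sim\ }\HH^{2c}(E,\cP)\longrightarrow\HH^{2c}(\hat E,\cP)\\
&\xleftarrow{\ \sim\ }\HH^{2c}(\hat E,C)\longrightarrow\HH^{2c}(\hat G,\Z)=\HH^{2c}_{\hat\cX_S}(Y\times\hat S,\Z).
\end{split}
\end{equation}
Let $\zeta$ be the image of $z$. We define $\lambda_{\bar T}(z)$ to be the restriction of $\zeta$ to
\[
\HH^{2c}_Q(O,\Z)\cong\HH^{2p}(Q,\Z)\cong\HH^{2p}(Y,\Z),
\]
where we use the Thom isomorphism and Lemma \ref{lem open}.

(1) Choose the open subset $T'\subseteq \bar T'$ inside $g^{-1}T$. Then $g$ induces morphisms $R'\to R$, $\cP\to\cP'$ and $C\to C'$, and the last one commutes with evaluation. They give a map between the two diagrams \eqref{eq chain}. For $g=\mathrm{id}$ this shows that $\lambda_{\bar T}$ is independent of $T$. For general $g$ it proves (1).

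(2) Each group in \eqref{eq chain} maps to the corresponding cohomology group without supports, compatibly with all the arrows. The class of $z$ defines an element
\[
\gamma\in\HH^{2c}(Y\times\hat T,\Z)=\HH^{2c}(Y\times\hat B,\cP)=\HH^{2c}(Y,C).
\]
Its restriction to $\HH^{2c}(Y\times\hat S,\cP)$ is the image of $\pr_Y^*\gamma\in\HH^{2c}(Y\times\hat S,C)$. By the second isomorphism of Lemma \ref{lem lefschetz}, the element of $\HH^{2c}(\hat E,C)$ determined by $z$ must therefore map to $\pr_Y^*\gamma$. Evaluation at a point sends $\gamma$ to $i_*[z_x]$; note that this class is independent of $x$, being the restriction of a class on $Y\times\bar T$. Hence $\zeta$ maps to $\pr_Y^*i_*[z_x]$ in $\HH^{2c}(O,\Z)$. On the other hand, the class of $Q$ in $O$ is $\pr_Y^*e$, so the image of $\zeta$ is $\pr_Y^*(e\cup\lambda_{\bar T}(z))$. We conclude by Lemma \ref{lem open}.

(3) Take $T=B$, so that $\cP=\Z$. The unit $\Z\to C$ is a section of both the adjunction morphism and the evaluation. Thus $\zeta$ is simply the pullback of the class of $\pr_Y^*y$ in $\HH^{2c}_\cX(Y\times B,\Z)$. That class is the product of $[y]$ with the Thom class of $\cX$. By transversality, the Thom class of $\cX$ pulls back to the Thom class of $Q$ in $O$.

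(4) By (1), embedded resolution and additivity, we may assume that $z$ is the class of a subvariety $Z\subseteq Y\times\Delta$, where $\Delta\subset\bar T$ is a smooth divisor. Let $\nu\geq1$. By Kawamata's covering lemma \cite[Proposition 4.1.12]{laz}, there is a finite flat morphism of alterations $g:\bar T'\to\bar T$ such that $g^*\Delta=\nu\Delta'$ with $\Delta'$ smooth. The sheaf $\mathcal O_{\nu\Delta'}$ is a successive extension of $\nu$ line bundles on $\Delta'$, all of which are flat over $\Delta$. Hence $g^*z=\nu[Z\times_\Delta\Delta']$. By (1), the class $\lambda_{\bar T}(z)$ is divisible by $\nu$. This holds for all $\nu$, and $\HH^{2p}(Y,\Z)$ is finitely generated, so $\lambda_{\bar T}(z)=0$.
\end{proof}

\section{Applications to the integral Nori conjecture}

Let $\kappa\subset\C$ be a countable algebraically closed field over which $Y$ and the $A_{ij}$ are defined. We take \textit{very general} to mean that the point of $\prod_i|L_i|$ which defines $X$ lies in no proper closed subset defined over $\kappa$. By choosing the redundant coordinates algebraically independent, we lift it to a point $b\in B$ with the same property. Thus $X=\cX_b$.

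\begin{lem}\label{lem generic}
There is a homomorphism $\lambda_0:\CH^p(X)\to\HH^{2p}(Y,\Z)$ which vanishes on algebraically trivial cycles and satisfies
\[
\lambda_0(y|_X)=[y],\qquad e\cup\lambda_0(z)=i_*[z]
\]
for all $y\in\CH^p(Y)$ and $z\in\CH^p(X)$.
\end{lem}
\begin{proof}
Let $\Omega\subset\C$ be the algebraic closure of $\kappa(b)\cong\kappa(B)$. Consider the pairs $(\bar T,x)$, where $\bar T$ is an alteration defined over $\kappa$ and $x\in\bar T(\C)$ lies over $b$. Such a pair identifies $\kappa(\bar T)$ with a finite extension of $\kappa(b)$ inside $\Omega$. Every finite extension arises in this way, and any two pairs are dominated by a third.

A class $z\in\CH^p(X_\Omega)$ is defined over some $\kappa(\bar T)$. Taking the closure of a representative gives a class $\bar z\in Z(\bar T)$ with $\bar z_x=z$. We put $\lambda_0(z)=\lambda_{\bar T}(\bar z)$. After pullback to a sufficiently large pair, two choices of $\bar z$ differ by a class supported over a proper closed subset. Hence $\lambda_0$ is a well-defined homomorphism on $\CH^p(X_\Omega)$, by (1) and (4) of Proposition \ref{prop global}.

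The algebraically trivial classes form a divisible group, because they are generated by images of Jacobians of curves. They are therefore killed by $\lambda_0$. The group of cycles modulo algebraic equivalence is unchanged by an extension of algebraically closed fields, so $\lambda_0$ extends to $\CH^p(X)$. For the same reason, every cycle on $Y$ is algebraically equivalent to one defined over $\kappa$. The two formulas now follow from (3) and (2) of Proposition \ref{prop global}.
\end{proof}

\subsection{Special case: projective space}

\begin{thm}\label{thm projective}
Let $X\subset\PP^{n+r}$ be a very general complete intersection of multidegree $(d_1,\ldots,d_r)$ and let $1\leq k\leq n$. If $d_i\geq (n-k+1)(k+1)/k$ for all $i$, then the degree of every $k$-dimensional subvariety $Z\subseteq X$ is divisible by $d_1\cdots d_r$.
\end{thm}
\begin{proof}
Condition \eqref{eq bound} holds with $m=\min_i d_i$. Let $h$ be the hyperplane class and write $\lambda_0(Z)=ah^p$ with $a\in\Z$. Lemma \ref{lem generic} gives $i_*[Z]=a\,d_1\cdots d_r\,h^c$.
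\end{proof}

\subsection{General case: arbitrary ambient varieties}

\begin{thm}\label{thm general}
Let $X\subset Y$ be very general and assume \eqref{eq bound}. Then there is a homomorphism $\lambda:\CH^p(X)\to\HH^{2p}(Y,\Z)$ which vanishes on algebraically trivial cycles and has the following properties.

(1) $\lambda(y|_X)=[y]$ for all $y\in \CH^p(Y)$.

(2) $\lambda(z)|_X=[z]$ for all $z\in\CH^p(X)$.

(3) For every $z$, some positive multiple of $\lambda(z)$ is an algebraic class on $Y$.
\end{thm}

\begin{proof}
Up to algebraic equivalence, a given class $z$ has the form $\bar z_x$ as in the proof of Lemma \ref{lem generic}. We may assume that $\kappa(\bar T)/\kappa(B)$ is Galois with group $\Gamma$ and, by equivariant resolution, that $\Gamma$ acts on $\bar T$. For $g\in\Gamma$ put
\[
z^g=(g^*\bar z)_x=\bar z_{gx}\in\CH^p(X).
\]
Over a Zariski neighborhood of $b$, the family $\cX$ is smooth and $\bar T$ is a connected finite \'etale cover. Hence the classes $[z^g]$ form the monodromy orbit of $[z]$.

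The sum of the $z^g$ comes from the generic fiber of $\cX\to B$. By the projective bundle formula, $\CH^*(\cX)$ is generated over $\CH^*(Y)$ by the hyperplane classes of $B$, and these vanish on the generic fiber. Thus
\begin{equation}\label{eq trace}
\sum_{g\in\Gamma}z^g=y|_X\quad\text{for some } y\in\CH^p(Y).
\end{equation}

Assume first that $2p>n$. We take $\lambda=\lambda_0$, so that (1) holds. By Lemma \ref{lem generic},
\[
i_*(\lambda(z)|_X)=e\cup\lambda(z)=i_*[z].
\]
Since $2k<n$, the map $i_*:\HH_{2k}(X,\Z)\to\HH_{2k}(Y,\Z)$ is bijective, and (2) follows. Proposition \ref{prop global} (1) gives $\lambda(z^g)=\lambda(z)$. Then \eqref{eq trace} gives $|\Gamma|\,\lambda(z)=[y]$, which is (3).

Assume now that $2p\leq n$. Then $i^*$ is injective in degree $2p$, and it suffices to show that $[z]$ lies in its image. Indeed, we can then define $\lambda(z)=(i^*)^{-1}[z]$, and (1) and (2) are clear. Moreover $[z]$ is then monodromy invariant, so (3) again follows from \eqref{eq trace}. For $2p<n$, the map $i^*$ is surjective.

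For $2p=n$ we follow the classical argument of Lefschetz. In this case \eqref{eq bound} gives $m\geq4$. Let $Y'\subseteq Y$ be defined by the first $r-1$ equations of $X$, so that $\HH^n(Y',\Z)=\HH^n(Y,\Z)$. The cokernel of $i^*$ embeds in $\HH^{n+1}(Y',X;\Z)\cong\HH_{n+1}(Y'\backslash X,\Z)$. This group is torsion-free, because $Y'\backslash X$ is smooth and affine of dimension $n+1$. We may therefore use rational coefficients.

There is an orthogonal decomposition of Hodge structures $\HH^n(X,\Q)=\HH^n(Y',\Q)\oplus V$. The vanishing cohomology $V$ is primitive with respect to $L_r$, and it is irreducible under the monodromy obtained by varying the last equation \cite[Chapters 2 and 3]{voisin}. Suppose that $[z]$ has a nonzero component in $V$. The monodromy translates of this component are Hodge classes and span $V$. By the Hodge--Riemann relations, the intersection form on $V$ is then definite.

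As $m\geq4$, the line bundle $L_r$ generates $4$-jets. Hence one of its sections has, at some point of $Y'$, the leading term $x_0^4+\cdots+x_n^4$. The Milnor fiber of this singularity is the affine Fermat quartic of dimension $n$. Its middle homology surjects onto the primitive homology of the projective Fermat quartic, compatibly with the intersection forms. The primitive Hodge numbers $h^{p,p}$ and $h^{p+1,p-1}$ of this quartic are both nonzero, so the forms are indefinite. The Milnor fiber embeds in a nearby smooth section of $Y'$, and its cycles vanish in $Y'$ because they lie in a ball. Thus the form on $V$ is indefinite. This contradiction shows that $[z]$ comes from $Y$.
\end{proof}

\begin{cor}\label{cor chow}
Keep the assumptions of Theorem \ref{thm general}.

(1) If $Y$ satisfies the integral Hodge conjecture in degree $2p$, then every cycle of codimension $p$ on $X$ has the same integral class as the restriction of a cycle on $Y$.

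(2) If the cycle class maps of $Y$ are bijective, then $\CH^p(X)=\CH^p(Y)\oplus\ker\lambda$, and $\ker\lambda$ consists of homologically trivial cycles. If moreover $r=1$, then
\[
\CH^{p+1}(Y\backslash X)=\CH^{p+1}(Y)\,/\,c_1(L_1)\cdot\CH^{p}(Y).
\]

(3) Let $y\in\CH^p(Y)$ and $\nu\in\Z$. If $[y]\notin\nu\HH^{2p}(Y,\Z)$, then $y|_X$ is not a multiple of $\nu$ modulo algebraic equivalence. In particular, if $[y]\neq0$, then $y|_X$ is not algebraically trivial, even when $[y]$ is a torsion class.
\end{cor}

\begin{proof}
By Theorem \ref{thm general} (3), every $\lambda(z)$ is an integral Hodge class. Under the assumption of (1) it is algebraic, and it restricts to $[z]$. This proves (1).

Under the assumption of (2), we may view $\lambda$ as a map to $\CH^p(Y)$. It is then a left inverse of the restriction, and its kernel is homologically trivial by Theorem \ref{thm general} (2). If $r=1$, then $i_*z=c_1(L_1)\cdot\lambda(z)$ in $\CH^{p+1}(Y)$, since both sides have the same class. The formula follows from the surjectivity of $\lambda$ and the exact sequence
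\[
\CH^p(X)\longrightarrow\CH^{p+1}(Y)\longrightarrow\CH^{p+1}(Y\backslash X)\longrightarrow0.
\]
For (3), apply $\lambda$ to $y|_X$.
\end{proof}

\begin{rmk}
Let $Y$ be a smooth quadric of dimension $2p$ with $p<n<2p$, and let $y$ be the difference of two linear subspaces of dimension $p$ from the two rulings. Then $e\cup[y]=0$, so $y|_X$ is homologically trivial. Nori's theorem \cite{nori} shows that $y|_X$ has infinite order in the Griffiths group of $X$ when the degrees are large. Since $[y]$ is part of a basis of $\HH^{2p}(Y,\Z)$, Theorem \ref{thm general} shows that $y|_X$ generates a direct summand $\Z$ of the Griffiths group, as soon as all degrees are at least $2n$.
\end{rmk}

\end{document}
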